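# Topological Classification of Exponentially Local and Mobility-Gapped Insulators in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify non-interacting insulators on $\ell^2(\mathbb Z^d)\otimes\mathbb C^N$, at fixed $N$, for every $d\ge1$ and all ten Altland–Zirnbauer classes. If deformations keep the gap and the exponential decay uniform and move each matrix element continuously, the phases are exactly the entries of the Kitaev table. No bulk non-triviality hypothesis is needed, and the higher homotopy groups are also those of Kitaev's classifying space. The same table classifies weakly-local insulators with a mobility gap. For norm-continuous deformations the table is in general wrong, and we determine all components of the space of exponentially local bulk insulators.

## 1. Introduction

The Hall conductance of an insulator does not change while its gap stays open. Kitaev's periodic table [Ki] lists the analogous quantized indices for each dimension and symmetry class. It also predicts a converse: insulators with equal indices can be deformed into each other. K-theory gives such deformations only after extra orbitals are added, and its answer depends on the meaning given to locality.

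Chung and Shapiro posed the problem without extra orbitals, as the computation of the path-components of a space of Hamiltonians. They solved it for $d=1$ in [CS1] and for all $d$ in [CS3]. Both theorems use the norm topology, assume bulk non-triviality, and express locality as compactness of the hopping between half-lines or cones. Their paths may therefore leave the class of exponentially local Hamiltonians.

For exponential locality, [CS1] treats class AIII in $d=1$. The stability theorem of Kato, Kishimoto and Tsutaya [KKT] for unitary groups of uniform Roe algebras reduces class AIII to K-theory in every dimension. We know of no earlier classification at fixed $N$ in the other nine classes.

In the mobility gap regime, stability of indices is studied in [Sh, BSS, St]. A classification is obtained in [CS1, §7] for $d=1$, but with a topology pulled back along $H\mapsto\operatorname{sgn}H$ and with zero modes excluded. Its authors regard the problem as unsolved.

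We prove three results, each for all $d$, $N$ and symmetry classes.

1. **Spectral gap (Theorem 3.1).** Under entrywise continuous deformations with uniform gap and decay, exponentially local insulators are classified by the Kitaev table, with no further hypothesis. Families over any compact metric space are classified as well. A real-space description of Kitaev's classifying spaces, with spatial symmetries allowed, is conjectured in [YQ, Conjecture II.1]. Ours is a theorem of this kind for on-site symmetries.
2. **Mobility gap (Theorem 4.2).** The table also classifies weakly-local, mobility-gapped insulators. Localized eigenvalues may cross the Fermi energy during a deformation.
3. **Norm topology (Theorem 5.3).** In the topology of [CS1, CS3], we classify exponentially local bulk insulators completely. The index suffices exactly when $d\le d_\Sigma$ in Table 1. So the change of topology in the first result cannot be avoided.

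| $\Sigma$ | A | AIII | AI | BDI | D | DIII | AII | CII | C | CI |
|---|---|---|---|---|---|---|---|---|---|---|
| $n$ | 0 | 1 | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
| $d_\Sigma$ | 0 | 1 | 0 | 1 | 2 | 3 | 0 | 1 | 2 | 3 |

*Table 1. The entry of the Kitaev table is $K_{n-d}(\mathbb C)$ in classes A and AIII, and $KO_{n-d}(\mathbb R)$ otherwise.*

The first two results rest on a dilation of the lattice that brings vacant sites in from infinity. The vacancies replace the extra orbitals of K-theory. The third rests on a dimension count for Schur complements in large cubes.

Several ingredients are borrowed. The index comes from the coarse Mayer–Vietoris principle [HRY], as in [EM]. Removing a half-space system by sending it to infinity is a form of the Eilenberg swindle; compare Kubota's construction of Kitaev's spectrum for spin systems [Ku]. Compressing a stabilized homotopy into a trivial region is the strategy of [CS3]. Large tiles with small boundary were used to prove cancellation in [Ph].

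Two questions remain open here. The interpolating Hamiltonians in Theorem 4.2 are weakly local, and we do not know whether they can be chosen exponentially local when the endpoints are. In the norm topology we do not classify the non-bulk components, which occur only in classes A, AI and AII.

Section 2 sets up the spaces and the index. Sections 3–5 prove the three results, and the appendices supply two auxiliary facts.

**Notations and conventions.**

- $\mathbb N=\{1,2,\dots\}$, $\langle x\rangle=1+|x|$, and $\epsilon_1,\dots,\epsilon_d$ is the standard basis of $\mathbb Z^d$.
- $A_{xy}$ is the block of $A$ between the sites $x,y$, and $\mathcal K$ denotes the compact operators.
- $H$ is *gapped* if it is invertible and *flat* if $H^2=1$. Its Fermi projection is $P=\chi_{(-\infty,0)}(H)$.
- For a real C\*-algebra $B$, $K_j(B)$ means $K_j(B\otimes\mathbb C)$ in classes A and AIII and $KO_j(B)$ otherwise. We put $K^j(T,T_0)=K_{-j}(C_0(T\setminus T_0,\mathbb R))$. The table entry is then $K^{d-n}(\mathrm{pt})$.

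## 2. Locality, symmetry constraints and the index

### 2.1 Symmetries

The internal space $V=\mathbb C^N$ carries those of the symmetries $\Theta,\Xi,\Pi$ that are present in the class $\Sigma$, with the conventions of [CS1]. In particular, the two eigenspaces of $\Pi$ in $V$ have equal dimension. The symmetries act site by site.

A *Hamiltonian* is a bounded self-adjoint operator that commutes with $\Theta$ and anticommutes with $\Xi$ and $\Pi$. A *gauge operator* is a linear operator that intertwines all the symmetries. A *$\Sigma$-space* is a finite-dimensional Hilbert space carrying the symmetries. We use two standard facts of linear algebra.

- **(L1)** $\Sigma$-spaces are semisimple, so direct summands cancel. A $\Sigma$-space with a flat Hamiltonian is a sum of minimal ones, called *atoms*, with unique multiplicities. Classes A, AI and AII have two atoms, namely $\pm1$ on the irreducible $\Sigma$-space. Each other class has one.
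- **(L2)** The gauge unitaries of $V^m$ form a product of at most two unitary, orthogonal or symplectic groups. Its group of components is abelian and independent of $m$. Every element of the identity component is $\exp X$ for a skew-adjoint gauge operator $X$ with $\|X\|\le\pi$.

Merging sites in pairs replaces $V$ by $V\oplus V$ and changes none of the spaces studied below. We may thus assume that $V$ carries a flat Hamiltonian $e$ which, in classes A, AI and AII, contains both atoms equally often. We also write $e$ for any direct sum of copies of it.

We use the following description of K-theory [vD, Ke, BL].

**Fact 2.1.** *Let $B$ be a real C\*-algebra. Consider the invertible Hamiltonians in $e+M_m(B)\otimes_{\mathbb R}\operatorname{End}V$, for all $m$, and identify $H$ with $H\oplus e$. Their norm-homotopy classes form, under direct sum, the group $K_n(B)$. This identification is natural in $B$.*

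### 2.2 Families and deformations

An operator is *exponentially local* if $\|A_{xy}\|\le Ce^{-\mu|x-y|}$ for some $C,\mu>0$. Following [ST, BSS], it is *weakly local* if there are $\nu$ and constants $C_k$ with
$$\|A_{xy}\|\le C_k\langle x\rangle^{\nu}\langle x-y\rangle^{-k}\qquad(k\in\mathbb N).\tag{2.1}$$

**Definition 2.2.** Let $T$ be a compact metric space and $T_0\subseteq T$ a closed, possibly empty, subset. An exponentially local (or weakly-local) *family* over $(T,T_0)$ consists of gapped Hamiltonians $H_t$ on $\ell^2(\mathbb Z^d)\otimes V$ such that:

1. each $(H_t)_{xy}$ is continuous in $t$;
2. $\|H_t\|$, $\|H_t^{-1}\|$ and the locality constants are uniform in $t$;
3. $H_t=e$ for $t\in T_0$.

A *deformation* is a family over $(T\times[0,1],T_0\times[0,1])$.

The exponentially local families are the continuous maps into a space $\mathcal I$. Indeed, the set $\mathcal I_\kappa$ of Hamiltonians with $\|H^{-1}\|\le\kappa$ and $\|H_{xy}\|\le\kappa e^{-|x-y|/\kappa}$ is compact under entrywise convergence. Give $\mathcal I=\bigcup_{\kappa\in\mathbb N}\mathcal I_\kappa$ the inductive limit topology. Every compact subset then lies in some $\mathcal I_\kappa$. This notion of continuity is physically natural: varying a homogeneous magnetic field is continuous entrywise, though not in norm.

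### 2.3 Controlled operators

Let $\mathcal R_b$ be the set of bounded nondecreasing functions $r:[0,\infty)\to[1,\infty)$. Let $\mathcal R_w$ be the set of nondecreasing ones with $r(u)=O(u^\delta)$ for every $\delta>0$. We write $\mathcal R$ for either set, using $\mathcal R_b$ for exponential locality and $\mathcal R_w$ for weak locality. Both are closed under sums, products and the substitution $u\mapsto Cu+C$.

Consider norm-bounded families of operators on the real space $\ell^2(\mathbb Z^d\times\mathbb N)$, with entries in $C_0(T\setminus T_0)$. Such a family is *controlled* if, for some $r\in\mathcal R$, its entry between $(x,i)$ and $(y,j)$ vanishes unless
$$|x-y|,\ i,\ j\ \le\ r(\min(|x|,|y|)).$$
Replacing $\min$ by $\max$ gives the same class, since $r(u)=o(u)$. The controlled families form a $*$-algebra. Let $\mathcal A=\mathcal A_d(T,T_0)$ be its closure in the norm $\sup_t\|\cdot\|$.

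Interleaving copies of $\mathbb N$ gives $M_m(\mathcal A)\cong\mathcal A$. The corner embedding becomes conjugation by an isometric multiplier, which acts trivially on K-theory. So matrix indices in Fact 2.1 can be absorbed into $\mathbb N$.

We identify the physical Hilbert space with the layer $i=1$ and extend physical Hamiltonians by $e$ on the other layers. A family of Hamiltonians $K$ is called controlled if $K-e$ is.

**Lemma 2.3.** *Every family in Definition 2.2 is a uniform norm limit of controlled families. Conversely, a controlled family on the physical space has uniformly finite range if $\mathcal R=\mathcal R_b$, and is uniformly weakly local if $\mathcal R=\mathcal R_w$.*

*Proof.* For exponential locality, truncate and use the Schur test. For weak locality take $C_k\ge1\ge\varepsilon$ and put
$$r_\varepsilon(u)=\inf_{k\ge1}\big(C_{k+d+1}(1+u)^\nu/\varepsilon\big)^{1/k}\in\mathcal R_w.\tag{2.2}$$
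Delete the blocks with $|x-y|>r_\varepsilon(\min(|x|,|y|))$. By (2.1) and self-adjointness, each has norm at most $\varepsilon\langle x-y\rangle^{-d-1}$. The truncation $H^{(\varepsilon)}$ therefore satisfies $\|H-H^{(\varepsilon)}\|\le C\varepsilon$.

Conversely, a controlled $A$ satisfies $\|A_{xy}\|\le\|A\|\,(1+r(|x|))^k\langle x-y\rangle^{-k}$, and $(1+r(|x|))^k\le C_k\langle x\rangle$. ∎

Each family thus has a class $[H]\in K_n(\mathcal A)$.

### 2.4 The index

For $1\le k\le d$, let $I_k^\pm\subseteq\mathcal A$ be the closure of the controlled families whose rows and columns are supported in $\{\pm x_k\ge-r(|x|)\}$ for some $r\in\mathcal R$. These *half-space ideals* satisfy $I_k^++I_k^-=\mathcal A$.

The ideal $J=I_d^+\cap I_d^-=\overline{I_d^+I_d^-}$ is the closure of the controlled families supported in sets $\{|x_d|\le r(|x|)\}$. Write $x=(x',x_d)$. On such a set $|x|\le2|x'|+C$. Relabelling $(x_d,i)$ by a bijection $\mathbb Z\times\mathbb N\to\mathbb N$ that is polynomially bounded in both directions therefore gives $J\cong\mathcal A_{d-1}$. Define
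$$\partial:K_j(\mathcal A_d)\to K_j(\mathcal A_d/I_d^-)=K_j(I_d^+/J)\to K_{j-1}(J)=K_{j-1}(\mathcal A_{d-1}),$$
where the last arrow is the boundary map. Since $\mathcal A_0=C_0(T\setminus T_0)\otimes\mathcal K$, iteration gives the *index*
$$\operatorname{ind}=\partial^{\,d}:K_n(\mathcal A_d)\to K^{d-n}(T,T_0).$$
It is natural in $(T,T_0)$ and compatible with the inclusion $\mathcal R_b\subset\mathcal R_w$. For $\mathcal R_b$ and $T$ a point, it is the strong index of [EM].

**Lemma 2.4.** *The index is surjective. Its kernel is contained in the sum of the images of the groups $K_n(I_k^\pm)$.*

*Proof.* By exactness, $\ker\partial$ is the sum of the images of $K_j(I_d^+)$ and $K_j(I_d^-)$.

The shift in direction $d$ gives a homomorphism $\mathcal A_{d-1}\otimes C^*(\mathbb Z)\to\mathcal A_d$, where $C^*(\mathbb Z)$ is the real group algebra. External product with the class of the shift in $K_1(C^*(\mathbb Z))$ then defines
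$$\sigma:K_{j-1}(\mathcal A_{d-1})\to K_j(\mathcal A_d).$$
The Toeplitz extension, tensored with $\mathcal A_{d-1}$, maps into $0\to J\to I_d^+\to I_d^+/J\to0$. On the corner $x_d=0$, the map $\mathcal A_{d-1}\otimes\mathcal K\to J\cong\mathcal A_{d-1}$ is conjugation by an isometric multiplier. The unilateral shift has index $-1$, so $\partial\sigma=\pm\mathrm{id}$. This proves surjectivity.

Now let $\operatorname{ind}\xi=0$. By induction on $d$, $\partial\xi$ is a sum of half-space classes in dimension $d-1$. The map $\sigma$ takes these to half-space classes in dimension $d$. Finally, $\xi\mp\sigma\partial\xi\in\ker\partial$. ∎

## 3. Classification of spectrally-gapped insulators

**Theorem 3.1.** *For all $d\ge1$, $N$, $\Sigma$ and $(T,T_0)$, the index is a bijection*
$$\{\text{exponentially local families over }(T,T_0)\}/\text{deformation}\ \xrightarrow{\ \sim\ }\ K^{d-n}(T,T_0).$$
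*The same holds for weakly-local families. In particular, $\pi_0(\mathcal I)$ is the entry of the Kitaev table, and*
$$\pi_k(\mathcal I,e)\cong K^{d-n-k}(\mathrm{pt})\qquad(k\ge0).$$
*Two families of uniformly finite range with equal index are joined by a deformation of uniformly finite range.*

The proof uses two lemmas. One removes half-space classes and the other makes room for extra orbitals. Both move sites continuously between lattice points, as follows.

Let $\phi(u)=\prod_k\cos(\pi u_k/2)$ for $|u|_\infty\le1$ and $\phi(u)=0$ otherwise. For $z\in\mathbb R^d$ put
$$v_z=\sum_{y\in\mathbb Z^d}\phi(z-y)\,\delta_y .$$
This is a real unit vector, continuous in $z$ and equal to $\delta_z$ for $z\in\mathbb Z^d$.

**Lemma 3.2 (evacuation).** *The image in $K_n(\mathcal A)$ of any class in $K_n(I_k^\pm)$ is the restriction to $s=0$ of a class over $(T\times[0,1],T_0\times[0,1])$ whose restriction to $s=1$ is zero.*

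*Proof.* It suffices to treat $I_k^+$. Let $p(x)\in\{0,1\}$ be the parity of $x_k$. For $\tau\ge0$ define
$$U_\tau\delta_{(x,i)}=v_{x+\tau\epsilon_k}\otimes\delta_{2i-p(x)}.$$
These vectors have disjoint supports, so $U_\tau$ is an isometry.

Let $a$ be controlled and supported in $\{x_k\ge-r(|x|)\}$. On this set $|x|\le2|x+\tau\epsilon_k|+C$, uniformly in $\tau\ge0$. Hence $U_\tau aU_\tau^*$ is controlled uniformly in $\tau$, and each of its entries vanishes for large $\tau$.

With $\tau=s/(1-s)$, we obtain a homomorphism from $I_k^+$ to the algebra over $T\times[0,1]$. It vanishes at $s=1$. At $s=0$ it is conjugation by the isometric multiplier $U_0$. ∎

For $m\in\mathcal R$ let $S_m=\{(x,i):i\le m(|x|)\}$, so that $S_1$ is the physical layer. Call $\Psi:S_m\to\mathbb R^d$ *separated* if the vectors $v_{\Psi(x,i)}$ have disjoint supports. This holds if distinct points have images at distance at least $2\sqrt d$.

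For separated $\Psi$, the map $W\delta_{(x,i)}=v_{\Psi(x,i)}$ is a real isometry into $\ell^2(\mathbb Z^d)$. If $K-e$ is supported on $S_m$, put
$$\Psi_*K=e+W(K-e)W^*.$$
This is a Hamiltonian on the physical space. It is a copy of $K|_{S_m}$ on the range of $W$ and equals $e$ on the complement, so it is gapped whenever $K$ is, with uniform bounds.

A path $\Psi_s$ of separated maps, continuous in $s$ at each point, is *tame* if for some $r\in\mathcal R$
$$|\Psi_s(x,i)|\ge|x|,\qquad|\Psi_s(x,i)-\Psi_s(y,j)|\le r(\max(|x|,|y|))\,\langle x-y\rangle .$$
A single map is tame if the constant path is. If $\Psi_s$ is tame and $K_t$ is controlled, then $(\Psi_s)_*K_t$ is a controlled family in $(t,s)$. Indeed, the first inequality makes each entry a fixed finite sum of continuous terms, and the two inequalities together bound the range.

**Lemma 3.3 (making room).** *For every $m\in\mathcal R$ there is a tame map $\Psi:S_m\to\mathbb R^d$ whose restriction to $S_1=\mathbb Z^d$ is joined to the inclusion $\mathbb Z^d\subset\mathbb R^d$ by a tame path.*

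*Proof.* We first dilate by a constant. For $a\in[0,\infty]$ and $u\in\mathbb Z$ put
$$\varphi_a(u)=u+\operatorname{sgn}(u)\max(|u|-a,0).$$
Then $\varphi_\infty(u)=u$ and $\varphi_0(u)=2u$. For fixed $u$, the function is continuous in $a\in[0,\infty]$. It is $2$-Lipschitz in $u$, and $|\varphi_a(u)|\ge|u|$.

Suppose $j\le a\le j+1$ with $j\ge0$ an integer. The integers $0\le u\le j$ are fixed. For $u>j$, the vector $v_{\varphi_a(u)}$ is supported in $\{2u-j-1,\,2u-j\}$. These supports are disjoint, and negative $u$ are symmetric. So $\varphi_a$ is separated.

Applying $\varphi_a$ in every coordinate gives a tame path from $x\mapsto x$ to $x\mapsto2x$. Repeating this, we reach $x\mapsto qx$, where $q\ge2\sqrt d$ is a power of two.

Next we dilate by a position-dependent factor. Replace $m$ by the larger function
$$u\mapsto\sup_{w\ge0}\ m(w)\min\Big(1,\frac{1+u}{1+w}\Big),$$
which is still in $\mathcal R$. Now $m(u)/(1+u)$ is nonincreasing. Put $\lambda_s=1-s+2sm$ and $\psi_s(x)=q\lambda_s(|x|)\,x$. For $|x|\ge|y|$,
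$$\psi_s(x)-\psi_s(y)=q\lambda_s(|y|)(x-y)+q\big(\lambda_s(|x|)-\lambda_s(|y|)\big)x .$$
We have $x\cdot(x-y)\ge0$ and $0\le\lambda_s(|x|)-\lambda_s(|y|)\le\lambda_s(|x|)|x-y|/\langle x\rangle$. Hence
$$q\lambda_s(|y|)\,|x-y|\le|\psi_s(x)-\psi_s(y)|\le2q\lambda_s(|x|)\,|x-y|.\tag{3.1}$$
So $\psi_s$ is a tame path starting at $x\mapsto qx$.

Finally, set $\Psi(x,i)=\psi_1(x)+q(i-1)\epsilon_1$. For $x\ne y$ with $|x|\ge|y|$, we have $m(|x|)\le2m(|y|)|x-y|$. Then (3.1) gives $|\psi_1(x)-\psi_1(y)|\ge q\,m(|x|)$. The two offsets differ by at most $q(m(|x|)-1)$. Distinct points of $S_m$ therefore have images at distance at least $q$.

Also $|\Psi(x,i)|\ge q\,m(|x|)(2|x|-1)\ge|x|$ for $x\neq0$. Together with (3.1), this shows that $\Psi$ is tame. ∎

*Proof of Theorem 3.1.* **Invariance.** A deformation has an index in $K^{d-n}(T\times[0,1],T_0\times[0,1])$. Its restrictions to the two ends agree by homotopy invariance of topological K-theory.

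**Surjectivity.** It suffices to treat $\mathcal R_b$. By Lemma 2.4 and Fact 2.1, any value of the index is attained by a controlled invertible $K$, with $K-e$ supported on $i\le m$ for a constant $m$. Consider the bijection of $\mathbb Z^d\times\mathbb N$ given by
$$(x,\ lm+i)\mapsto\big((mx_1+i-1,x_2,\dots,x_d),\ l+1\big)\qquad(l\ge0,\ 1\le i\le m).$$
It induces an automorphism of $\mathcal A$ that preserves every half-space ideal. On their intersection $C_0(T\setminus T_0)\otimes\mathcal K$ it is conjugation by a constant unitary. So it preserves the index, and it carries $K$ to the physical space.

**Injectivity.** Let $\operatorname{ind}H=\operatorname{ind}H'$. The segment from a family to a sufficiently close truncation is a deformation. So we may assume that $H$ and $H'$ are controlled.

By Lemma 2.4, $[H]-[H']$ is a sum of half-space classes. Apply Lemma 3.2 to each summand and add the constant class $[H']$. This gives a class over $T\times[0,1]$ that restricts to $[H]$ and $[H']$ at the ends.

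Represent this class by an invertible family. By Fact 2.1, its ends are norm-homotopic to $H$ and $H'$, using extra layers. Attach these homotopies. Then approximate by a controlled family, correcting linearly in $s$ to keep the ends. We obtain a controlled, uniformly gapped family $K_s$ with $K_0=H$ and $K_1=H'$. Moreover, $K_s-e$ is supported on some $S_m$.

Take $\Psi$ from Lemma 3.3. Then $\Psi_*K_s$ is a deformation on the physical space from $\Psi_*H$ to $\Psi_*H'$. Since $H-e$ and $H'-e$ are supported on $S_1$, the tame path in Lemma 3.3 deforms $H$ to $\Psi_*H$ and $H'$ to $\Psi_*H'$.

All three deformations are controlled and equal $e$ over $T_0$, so Lemma 2.3 finishes the proof. The homotopy groups are the case $(T,T_0)=(S^k,\mathrm{pt})$. ∎

## 4. The mobility gap regime

For $0<\delta\le1$, let $B_1(\delta)$ be the set of Borel functions $f$ with $|f|\le1$ that are constant on each of $(-\infty,-\delta]$ and $[\delta,\infty)$. A *ground state* of $H$ is a flat Hamiltonian $h$ with $hH=|H|$. It equals $\operatorname{sgn}H$ off $\ker H$ and prescribes how the zero modes are filled.

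**Definition 4.1.** A Hamiltonian $H$ on $\ell^2(\mathbb Z^d)\otimes V$ is *mobility-gapped* if, for some $\delta$:

1. $H$ and all $f(H)$ with $f\in B_1(\delta)$ are weakly local, with common constants;
2. the eigenvalues of $H$ in $(-\delta,\delta)$ have finite multiplicity;
3. $H$ has a weakly-local ground state $h$.

A *mobility-gapped deformation* is a norm-bounded, entrywise continuous path of such Hamiltonians, with $\delta$ and all locality constants independent of the parameter. The ground states need not vary continuously.

Conditions 1 and 2 are the definition of [BSS], except that $H$ itself need only be weakly local. They hold almost surely under Anderson localization. (The variant quoted in [CS1] uses different weights in place of (2.1).) Condition 3 follows from condition 1 if $\ker H=0$. It also follows in classes A, AI and AII, with $h=1-2P$.

**Theorem 4.2.** *For all $d\ge1$, $N$ and $\Sigma$, the index $\operatorname{ind}H:=\operatorname{ind}h$ does not depend on the weakly-local ground state $h$. It is a bijection from the deformation classes of mobility-gapped Hamiltonians onto the entry of the Kitaev table. Every class contains a spectrally gapped Hamiltonian of finite range.*

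*Proof.* Use $\mathcal R_w$. Two ground states differ by an operator of finite rank. The index factors through $\mathcal A/I_d^-$, and $I_d^-$ contains the compact operators. So $\operatorname{ind}H$ is well defined.

**Invariance.** Let $H_t$ be a deformation with ground states $h_t$, and let $t_l\to t$. Along a subsequence, $h_{t_l}$ converges entrywise to some $G$. By uniform weak locality, $h_{t_l}\to G$ and $H_{t_l}\to H_t$ strongly. So $G$ is flat and weakly local. The identity $h_{t_l}H_{t_l}=|H_{t_l}|$ passes to the limit, so $G$ is a ground state of $H_t$.

The $h_{t_l}$ and $G$ form a weakly-local family over the compact space $\mathbb N\cup\{\infty\}$. A K-theory class on this space is constant near $\infty$. Hence $\operatorname{ind}H_{t_l}=\operatorname{ind}H_t$ eventually along the subsequence. Since the sequence was arbitrary, the index is locally constant in $t$.

**Completeness.** The path $H_s=(1-s)H+sh$ has ground state $h$ and satisfies condition 2. For $f\in B_1(\delta)$,
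$$f(H_s)=\tilde f(H)+\tfrac12\big(f(s)-f(-s)\big)(h-\operatorname{sgn}H).$$
Here $\tilde f(\lambda)=f((1-s)\lambda+s\operatorname{sgn}\lambda)$ for $\lambda\ne0$, and $\tilde f(0)=\frac12(f(s)+f(-s))$. Since $\delta\le1$, we have $\tilde f\in B_1(\delta)$. So $H_s$ is a mobility-gapped deformation from $H$ to $h$.

If two indices agree, Theorem 3.1 joins the two ground states by a uniformly gapped, weakly-local path. Choose $\delta$ smaller than its gap. Along the path, each $f\in B_1(\delta)$ acts as a bounded linear combination of $1$ and $\operatorname{sgn}$. By Lemma A.1, the path is a mobility-gapped deformation.

Finally, Theorem 3.1 realizes every value of the index by a gapped Hamiltonian of finite range. ∎

**Example 4.3.** Condition 3 cannot be dropped. In a fully dimerized Su–Schrieffer–Heeger chain, bring in two unpaired sites from $\pm\infty$ by three-site rotations, and pair them when they meet. Conditions 1 and 2 hold uniformly along this path. Yet it switches the dimerization and so changes the index.

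## 5. Classification in the norm topology

Now $T$ is a point and $\mathcal R=\mathcal R_b$. Write $H\simeq H'$ if the two are joined by a norm-continuous path of gapped, exponentially local Hamiltonians. A gapped path in the norm closure can be replaced by a polygonal path whose inner vertices have finite range. So passing to the closure does not change this relation.

Let $\mathsf W^j=H^j(\mathbb Z^d;\ell^\infty(\mathbb Z^d,\mathbb R))$, the cohomology of bounded real cochains on the cubic lattice. Thus $\mathsf W^d$ consists of bounded functions modulo divergences of bounded currents. Appendix B proves the following.

**Proposition 5.1.** *There is an isomorphism*
$$K_n(\mathcal A)\cong K^{d-n}(\mathrm{pt})\oplus\bigoplus_j\mathsf W^j$$
*under which the index is the first projection. The sum runs over $1\le j\le d$ with $j\equiv d-n$, modulo $2$ in classes A and AIII and modulo $4$ otherwise. Each $\mathsf W^j$ is a real vector space with the cardinality of the continuum.*

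For a gapped, exponentially local Hamiltonian $K$ on $\ell^2(\mathbb Z^d)\otimes V^m$, define its *filling* by
$$\varrho_K(x)=N^{-1}\operatorname{tr}P_{xx}-m/2.$$
The class of $\varrho_K$ in $\mathsf W^d$ depends only on $[K]$. Indeed, along a gapped segment, $P$ and $B=[\dot P,P]$ are exponentially local by the Combes–Thomas estimate, and $\dot P=[B,P]$. Therefore
$$\operatorname{tr}\dot P_{xx}=\sum_y\big(\operatorname{tr}B_{xy}P_{yx}-\operatorname{tr}B_{yx}P_{xy}\big).$$
The summand is an antisymmetric, exponentially decaying current. Routing it along shortest lattice paths gives a bounded current on the bonds.

**Definition 5.2.** A class is *bulk* if, for some $\eta>0$, the average of its filling over every sufficiently large cube lies in $[-\frac12+\eta,\frac12-\eta]$. An insulator is bulk if its class is.

For an insulator, this says that occupied and empty states both have uniformly positive density. Outside classes A, AI and AII, a symmetry exchanges $P$ and $1-P$. Then $\varrho=0$, and the condition always holds.

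**Theorem 5.3.** *For all $d\ge1$, $N$ and $\Sigma$, the map $H\mapsto[H]$ is a bijection from the norm path-components of exponentially local bulk insulators on $\ell^2(\mathbb Z^d)\otimes V$ onto the bulk classes in $K_n(\mathcal A)$. Outside classes A, AI and AII, it classifies all exponentially local insulators and its image is the whole group.*

**Corollary 5.4.** *In the norm topology, the Kitaev table is correct for exponentially local bulk insulators exactly when $d\le d_\Sigma$. Otherwise every value of the index is shared by uncountably many components.*

*Proof.* The sum in Proposition 5.1 is empty exactly when $d\le d_\Sigma$. This settles the seven classes in which every class is bulk.

In classes A, AI and AII, on-site Hamiltonians have index zero, since they split across a hyperplane. Their fillings exhaust $\mathsf W^d$ by (B.1). Adding such a class, we can give any class any constant filling in $(-\frac12,\frac12)$ without changing its index. ∎

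### 5.1 Cores and Schur complements

Tile $\mathbb Z^d$ by cubes $Q$ of side $L\ge2$. We allow Hilbert spaces $\bigoplus_Q\mathcal H_Q$, where the $\mathcal H_Q$ are $\Sigma$-spaces of bounded dimension. An operator is *cellular* if it is a direct sum over the cubes.

Write $K\sim K'$ if $wKw^*\simeq K'$ for a cellular gauge unitary $w$ between the two spaces. This is an equivalence relation compatible with direct sums. The *type* $\tau(c)$ of a gapped cellular Hamiltonian lists the multiplicities of the atoms in each $\operatorname{sgn}c_Q$. Equal types imply $c\sim c'$.

**Lemma 5.5.** *If $K\sim K'$ and both act on $\ell^2(\mathbb Z^d)\otimes V^m$, then $K\simeq K'$.*

*Proof.* Let $\gamma_Q$ be the component of $w_Q$ in the group of (L2). Along each row of cubes in direction $1$, solve $\gamma_Q=\beta_Q-\beta_{Q^-}$, where $Q^-$ precedes $Q$. Choose a gauge unitary $u_Q$ of $V^m$ in the component $\beta_Q$.

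For each $Q$, pick one bond from $Q$ to the next cube, with all these bonds disjoint. Let $v$ act as $u_Q\oplus u_Q^{-1}$ on the two ends of that bond and as $1$ elsewhere. The two-site blocks of $v$ lie in identity components, and so do the cube blocks of $wv^{-1}$. By (L2), both are joined to $1$ by norm-continuous paths of finite-range gauge unitaries. ∎

Let $K$ have range $R$, satisfy $|K|\ge g$, and have at most $M$ orbitals per site. Let $Q^\circ$ be the set of sites of $Q$ at distance more than $R$ from its complement. Put
$$\mu=M|Q\setminus Q^\circ|=O(L^{d-1}).$$

A *core* is a sum $F=\bigoplus F_Q$ of $\Sigma$-subspaces $F_Q\subseteq\mathcal H_{Q^\circ}$ such that the compression $K_F$ is boundedly invertible. This compression is cellular. Let $K/F$ be the Schur complement on $F^\perp$, which is gapped and has finite range.

With $E$ the projection onto $F$, the gauge operators $G_s=1-sK_F^{-1}EK(1-E)$ are invertible. The path $G_s^*KG_s$ gives
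$$K\simeq K_F\oplus K/F.\tag{5.1}$$
If $F'\subseteq F$ are both cores, then $\alpha=K_F/F'$ is cellular. The quotient formula for Schur complements gives
$$K/F'\simeq\alpha\oplus K/F,\qquad\tau(K_F)=\tau(K_{F'})+\tau(\alpha).\tag{5.2}$$

**Lemma 5.6.** *Let $G_Q\subseteq\mathcal H_{Q^\circ}$ be $\Sigma$-subspaces of codimension at most $\mu'$ in $\mathcal H_Q$. The spectral subspaces $\{|\lambda|\ge g\}$ of the compressions $K_{G_Q}$ form a core of codimension at most $2\mu'$ in each cube.*

*For $G_Q=\mathcal H_{Q^\circ}$, call this the standard core. Its negative spectral subspace in $Q$ has dimension $\operatorname{tr}(\chi_QP)+o(L^d)$, uniformly in $Q$. The same holds for the positive subspace with $1-P$.*

*Proof.* Since $KG_Q\subseteq\mathcal H_Q$, the space $\{\psi\in G_Q:K\psi\in G_Q\}$ has codimension at most $\mu'$ in $G_Q$. On it, $\|K_{G_Q}\psi\|=\|K\psi\|\ge g\|\psi\|$. So $K_{G_Q}$ has at most $\mu'$ eigenvalues in $(-g,g)$.

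For the second claim, take a continuous $f:\mathbb R\to[0,1]$ equal to $1$ below $-g$ and $0$ above $0$, so that $f(K)=P$. Approximate $f$ uniformly on $[-\|K\|,\|K\|]$ by a polynomial $p$. The diagonal blocks of $p(K)$ and $p(K_{G_Q})$ agree outside a boundary layer of fixed width. Hence $\operatorname{tr}f(K_{G_Q})=\operatorname{tr}(\chi_QP)+o(L^d)$. This trace differs from the dimension in question by at most $\mu$. The positive subspace is treated in the same way. ∎

These lemmas let us split off on-site Hamiltonians. Suppose $K$ acts on $\ell^2(\mathbb Z^d)\otimes V^m$. Let $b$ equal $e$ on some of the copies of $V$, and suppose $\tau(b)\le\tau(K_F)$ for a core $F$. Then (5.1), (L1) and Lemma 5.5 give
$$K\simeq K_1\oplus b,\tag{5.3}$$
where $K_1$ has finite range and acts on the remaining copies of $V$.

### 5.2 Cancellation

**Lemma 5.7.** *Let $H_1,H_1'$ be gapped finite-range Hamiltonians on the same space, with boundedly many orbitals per site. Suppose $H_1\oplus a\simeq H_1'\oplus a$, where $a$ is flat and on-site, also with boundedly many orbitals per site. Then, for all large $L$, there is a gapped cellular $s$ with*
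$$H_1\oplus s\sim H_1'\oplus s,\qquad\dim s_Q\le CL^{d-1},$$
*where $C$ is independent of $L$.*

*Proof.* Choose $K_0=H_1\oplus a,\ K_1,\dots,\ K_J=H_1'\oplus a$ of common range $R$, with $|K_j|\ge g$ and $\|K_{j+1}-K_j\|\le g/2$ for some $g\le1$. These choices do not involve $L$. Let $F_j$ be the standard core of $K_j$, and put $c_j=(K_j)_{F_j}$ and $\rho_j=K_j/F_j$.

The space $F_j$ is a core along the whole segment from $K_j$ to $K_{j+1}$. Hence $\rho_j\simeq K_{j+1}/F_j$, and $(K_{j+1})_{F_j}$ has type $\tau(c_j)$.

The intersection $F_j\cap F_{j+1}$ has codimension at most $4\mu$ per cube. By Lemma 5.6, it contains a core of $K_{j+1}$ of codimension at most $8\mu$. Apply (5.2) to the inclusions of this core in $F_j$ and in $F_{j+1}$. We obtain cellular $\alpha_j,\beta_j$, of dimension at most $8\mu$ per cube, with
$$\alpha_j\oplus\rho_j\sim\beta_j\oplus\rho_{j+1},\qquad\tau(c_j)-\tau(\alpha_j)=\tau(c_{j+1})-\tau(\beta_j).$$
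Put $\alpha=\bigoplus_j\alpha_j$ and $\beta=\bigoplus_j\beta_j$. Chaining these relations gives
$$\alpha\oplus\rho_0\sim\beta\oplus\rho_J,\qquad\tau(c_0)+\tau(\beta)=\tau(c_J)+\tau(\alpha).\tag{5.4}$$

Split $a=a^\circ\oplus a^\partial$, where $a^\circ$ is the part on the sets $Q^\circ$. At the two ends, the standard cores contain this part. So
$$c_0=c\oplus a^\circ,\quad\rho_0=\rho\oplus a^\partial,\qquad c_J=c'\oplus a^\circ,\quad\rho_J=\rho'\oplus a^\partial,$$
where $H_1\simeq c\oplus\rho$ and $H_1'\simeq c'\oplus\rho'$ by (5.1). Cancelling $\tau(a^\circ)$ in (5.4) gives $c\oplus\beta\sim c'\oplus\alpha$. With $s=a^\partial\oplus\alpha$,
$$H_1\oplus s\ \sim\ c\oplus\alpha\oplus\rho_0\ \sim\ c\oplus\beta\oplus\rho_J\ \sim\ c'\oplus\alpha\oplus\rho_J\ \sim\ H_1'\oplus s .$$
Finally, $\dim s_Q\le(8J+1)\mu$. ∎

*Proof of Theorem 5.3.* The class $[H]$ is invariant under norm homotopy, by Fact 2.1.

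**Surjectivity.** Represent a bulk class by a finite-range $K$ on $\ell^2(\mathbb Z^d)\otimes V^m$. By Lemma 5.6 and Definition 5.2, for large $L$ both spectral subspaces of the standard core have dimension at least $(m-1)NL^d/2$ in every cube. So (5.3) applies with $b=e$ on the layers $2,\dots,m$. The resulting $K_1$ acts on the physical space and has the given class.

**Injectivity.** Let $H,H'$ be bulk with $[H]=[H']$. We may assume that they have finite range. For large $L$, both spectral subspaces of each standard core have dimension at least $\eta NL^d/2$ in every cube, for some $\eta>0$.

Fix $q$ with $q^{-d}\le\eta$, and let $b=e$ on the sites of $q\mathbb Z^d$. Taking $L$ to be a large multiple of $q$, we obtain from (5.3)
$$H\simeq H_1\oplus b,\qquad H'\simeq H_1'\oplus b.$$
By Fact 2.1, $H_1\oplus a\simeq H_1'\oplus a$, where $a$ is the sum of $b$ and finitely many layers of $e$.

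Now apply Lemma 5.7 with a new, larger multiple $L$ of $q$. In each cube, $b$ contains at least $(L/q)^d$ copies of every atom, while $\dim s_Q\le CL^{d-1}$. For large $L$ we therefore have $b\sim s\oplus s'$ for some cellular $s'$. Hence $H_1\oplus b\sim H_1'\oplus b$, and Lemma 5.5 gives $H\simeq H'$. ∎

## Appendix A. Weak locality of the sign function

Whether analytic functions preserve weak locality is asked in [BSS, §2.3]. We need the following case.

**Lemma A.1.** *If $H$ is self-adjoint, invertible and weakly local with exponent $\nu$, then $\operatorname{sgn}H$ is weakly local with exponent $2\nu$. Its constants depend only on those of $H$ and on upper bounds for $\|H\|$ and $\|H^{-1}\|$.*

*Proof.* Let $H^{(\varepsilon)}$ be the truncation from Lemma 2.3. For small $\varepsilon$ it is uniformly gapped, and Cauchy's formula gives $\|\operatorname{sgn}H-\operatorname{sgn}H^{(\varepsilon)}\|\le C\varepsilon$. The binomial series for $\lambda(\lambda^2)^{-1/2}$ gives polynomials $p_l$ of degree at most $l$ with
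$$\|\operatorname{sgn}H^{(\varepsilon)}-p_l(H^{(\varepsilon)})\|\le Ce^{-cl}.$$

Fix $k\ge2\nu$ and put $D=|x-y|$. We may assume that $D$ exceeds a constant depending on $k$. If $D<\langle x\rangle^{2\nu/k}$, then $\|(\operatorname{sgn}H)_{xy}\|\le1\le\langle x\rangle^{2\nu}D^{-k}$.

Otherwise take $\varepsilon=D^{-k}$ and use the term of index $4k$ in (2.2). For $u\le|x|+D$,
$$r_\varepsilon(u)\le C_k\,(2\langle x\rangle D)^{\nu/4k}D^{1/4}\le C_k'\sqrt D .$$
So, within distance $D$ of $x$, the operator $H^{(\varepsilon)}$ hops by at most $C'_k\sqrt D$. Hence $p_l(H^{(\varepsilon)})_{xy}=0$ for $l<\sqrt D/C_k'$. It follows that
$$\|(\operatorname{sgn}H)_{xy}\|\le CD^{-k}+Ce^{-c_k\sqrt D}\le C_k''D^{-k}.\qquad∎$$

## Appendix B. K-theory of the uniform Roe algebra

The mapping-torus method used here is standard [FH]. For related computations see [KKT, FA].

*Proof of Proposition 5.1.* Let $X=\beta\mathbb Z^d$ and $Y=(X\times\mathbb R^d)/\mathbb Z^d$. Then
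$$\mathcal A=(C(X,\mathbb R)\rtimes\mathbb Z^d)\otimes\mathcal K,$$
which is Morita equivalent to $C(Y,\mathbb R)\rtimes\mathbb R^d$. The Connes–Thom isomorphism $K_j(B\rtimes\mathbb R)\cong K_{j-1}(B)$ holds in both real and complex K-theory [Sc]. It gives $K_n(\mathcal A)\cong K^{d-n}(Y)$.

The fibration $Y\to\mathbb T^d$ has totally disconnected fibre $X$, so
$$\check H^j(Y;\mathbb Z)=H^j(\mathbb Z^d;\ell^\infty(\mathbb Z^d,\mathbb Z)).$$
Non-metrizability causes no difficulty, since all these functors are continuous and $X$ is an inverse limit of metrizable totally disconnected $\mathbb Z^d$-spaces.

Consider the exact sequence
$$0\to\ell^\infty(\mathbb Z^d,\mathbb Z)\to\ell^\infty(\mathbb Z^d,\mathbb R)\to\operatorname{Map}(\mathbb Z^d,\mathbb R/\mathbb Z)\to0 .$$
The last module is coinduced, so its cohomology vanishes in positive degrees. On invariants the sequence is $0\to\mathbb Z\to\mathbb R\to\mathbb R/\mathbb Z\to0$. Therefore $\check H^0(Y;\mathbb Z)=\mathbb Z$ and
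$$H^j(\mathbb Z^d;\ell^\infty(\mathbb Z^d,\mathbb Z))\xrightarrow{\ \sim\ }\mathsf W^j\qquad(j\ge1).\tag{B.1}$$

The reduced integral cohomology of $Y$ thus consists of rational vector spaces and vanishes above degree $d$. By universal coefficients, its reduced mod $2$ cohomology is zero. The Atiyah–Hirzebruch spectral sequence now shows that $\widetilde K^{d-n}(Y)$ is a rational vector space. The Chern character, or the Pontryagin character in the real case, identifies it with the stated sum of the $\mathsf W^j$.

The index takes values in a finitely generated group, so it kills this divisible summand. By Lemma 2.4, it induces a surjective endomorphism of $K^{d-n}(\mathrm{pt})$. A surjective endomorphism of a finitely generated abelian group is an automorphism, which we absorb into the isomorphism.

Finally, an invariant mean splits $H^j(\mathbb Z^d;\mathbb R)\ne0$ off $\mathsf W^j$ for $1\le j\le d$. The space of bounded cochains has the cardinality of the continuum, and hence so does $\mathsf W^j$. ∎
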